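\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmIntro}{Theorem}
\newtheorem*{cora}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sC}{{}^*\mathbb{C}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\za}{\alpha}
\newcommand{\zb}{\beta}
\newcommand{\zg}{\gamma}
\newcommand{\ze}{\epsilon}
\newcommand{\zl}{\lambda}
\newcommand{\zk}{\kappa}
\newcommand{\zo}{\omega}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}

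\begin{document}
\title{Markov numbers and their prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the greatest prime factor of a Markov number $m$ tends to infinity with $m$. More precisely, the part of $m(9m^2-4)$ that is supported on a fixed finite set of primes is at most $m^{1/2+o(1)}$. The proof uses an expansion of the traces of simple closed curves on the once-punctured torus in terms of a limit of quotients of cluster variables.

We then apply the same expansion to the uniqueness conjecture of Frobenius. If $m$ is the largest entry of two different Markov triples, we show that the odd part of each of $m$, $3m-2$ and $3m+2$ is a product of two coprime factors of size $m^{1/2+o(1)}$. In particular, a large Markov number is unique as soon as one of these three numbers has a prime power factor greater than $m^{1/2+\ze}$.
\end{abstract}

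\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A \emph{Markov triple} is a solution in positive integers of the equation
\[a^2+b^2+m^2=3abm,\]
and its entries are called \emph{Markov numbers}. These numbers arose in Markov's work on binary quadratic forms \cite{Ma}, and they have since appeared in hyperbolic geometry, algebraic geometry and combinatorics, see \cite{A}. They are the values at $(1,1,1)$ of the cluster variables of the once-punctured torus \cite{BBH,Pr}. Thus they count perfect matchings of snake graphs \cite{MSW}, and the theorem of \c{C}anak\c{c}\i\ and Schiffler \cite{CS} expresses these counts as numerators of continued fractions. This description has led to precise results on the relative sizes of Markov numbers \cite{RS,LLRS}.

Much less is known about their divisors, which are the subject of this paper. Our starting point is the last section of \cite{CS}, where the authors compute the limit of the quotients of consecutive cluster variables along an alternating mutation sequence on the torus. We use this limit as a coordinate on the Markov surface.

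For a finite set $S$ of primes, let $[N]_S$ be the largest divisor of $N$ all of whose prime factors lie in $S$. Our first theorem bounds this divisor.

\begin{thmIntro}\label{thmA}
Let $S$ be a finite set of primes and let $\ze>0$. Then all but finitely many Markov numbers $m$ satisfy
\[ [\,m(3m-2)(3m+2)\,]_S\le m^{1/2+\ze}.\]
\end{thmIntro}

\begin{cora}
The greatest prime factor of a Markov number $m$ tends to infinity with $m$. The same holds for the greatest prime factors of $3m-2$ and of $3m+2$.
\end{cora}

Corvaja and Zannier proved in \cite{CZ2} that the greatest prime factor of the product of \emph{two} entries of a Markov triple tends to infinity. Their work leaves open the case of a single Markov number, and to our knowledge it has remained open since. The corollary settles it.

The \emph{multiplicity} of a Markov number $m$ is the number of Markov triples, up to permutation, whose largest entry is $m$. We call $m$ \emph{unique} if its multiplicity is one. The uniqueness conjecture, which goes back to Frobenius \cite{Fr}, says that every Markov number is unique. Our second theorem shows that a large counterexample must have three very special factorizations.

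\begin{thmIntro}\label{thmB}
For every $\ze>0$ there is an $m_0$ with the following property. Let $m\ge m_0$ be a Markov number that is not unique, and let $M$ be the odd part of any one of the numbers $m$, $3m-2$, $3m+2$. Then $M=fg$ with coprime integers $f,g$ such that
\[ m^{1/2-\ze}\le f,g\le m^{1/2+\ze}.\]
\end{thmIntro}

The factors $f$ and $g$ are given explicitly in terms of the two triples. Comparing them for several pairs of triples, we obtain a bound for the multiplicity.

\begin{thmIntro}\label{thmC}
Let $n\ge2$ and $\ze>0$. The following holds for all but finitely many Markov numbers $m$. If one of $m$, $3m-2$, $3m+2$ is divisible by a prime power greater than $m^{1/n+\ze}$, then the multiplicity of $m$ is less than $n$.

In particular, a prime power factor greater than $m^{1/2+\ze}$ implies that $m$ is unique.
\end{thmIntro}

Let us compare these statements with earlier work. Uniqueness for primes and prime powers is due to Baragar, Button and Schmutz \cite{Bar,Bu1,Schm}, see also \cite{LT}. Button extended it to $m=kp^e$ with $k<m^{1/4}$ in \cite{Bu2}, which requires a prime power factor greater than $m^{3/4}$. Criteria in terms of $3m\pm2$ were given in \cite{Bar,Zh,Sr}, and Chen and Chen treated $3m\pm2=kp^e$ with $k\le10^{10}$ in \cite{CC}. For large $m$, Theorem \ref{thmB} contains all these prime power criteria, and it needs no large prime factor at all. Its conclusion is a restrictive one, since the upper density of the integers $N$ with a divisor between $N^{1/2-\ze}$ and $N^{1/2+\ze}$ tends to zero with $\ze$, see \cite{Fo}. In other directions, almost all Markov numbers are composite \cite{BGS}, the multiplicity is always $O((\log\log 3m)^2)$ \cite{DLN}, and a verification of uniqueness up to $10^{500000}$ is reported in \cite{TZ}.

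We do not prove the uniqueness conjecture itself. Theorem \ref{thmA} is ineffective, and we have not computed the thresholds in Theorems \ref{thmB} and \ref{thmC}, whereas the older criteria hold for every $m$.

The proofs rest on one observation. For a large triple $(a,b,m)$ with maximum $m$, the simple closed curves on the torus provide about $2N$ independent polynomials of degree at most $N$ in $a,b$ whose values are at most $m^{1+o(1)}$. On the other hand, the fibres of the Markov surface over $3m=0,2,-2$ are pairs of conjugate lines, and on one such line these polynomials span only about $N$ dimensions. Suitable linear combinations are therefore small and highly divisible at the same time.

Several ingredients are classical. The description of Markov numbers as traces is due to Cohn \cite{Co}, and the almost linear behavior of their logarithms underlies \cite{Za,MR}. In Theorem \ref{thmA} we apply the Subspace Theorem to a filtration by order of vanishing, as in \cite{CZ1}. Theorem \ref{thmB} is an instance of Runge's method \cite{Ru}, in the spirit of Bombieri's theorem on curves \cite{Bo}, here carried out on varieties of dimension up to three. Its main difficulty is to show that the auxiliary polynomial does not vanish. For this we use the monodromy approach to equations with separated variables \cite{DLS}. The use of ultrapowers in Diophantine problems goes back to \cite{RR}.

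The plan of the paper is the following. Section \ref{sect prel} collects background material. In section \ref{sect exp} we expand the traces of closed curves, and in section \ref{sect seq} we construct the small polynomials. Theorem \ref{thmA} is proved in section \ref{sect gpf}. In section \ref{sect two} we show that two triples with the same maximum are independent in a suitable sense, and we deduce Theorems \ref{thmB} and \ref{thmC} in section \ref{sect uniq}.

\section{Preliminaries}\label{sect prel}

\subsection{Markov triples}\label{sect markov}
We refer to \cite{A} for the following facts. The entries of a Markov triple are pairwise coprime and not divisible by $3$, and every Markov number is the largest entry of some triple. The positive integer solutions of
\begin{equation}\label{eq markov} x^2+y^2+z^2=xyz\end{equation}
are exactly the triples $(x,y,z)=(3a,3b,3m)$ with $(a,b,m)$ a Markov triple. We call them \emph{trace triples}. Let $i=\sqrt{-1}$ and put
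\[\zo_0=x+iy,\qquad \zo_2=x-y+2i,\qquad \zo_{-2}=x+y+2i.\]
Equation (\ref{eq markov}) can be rewritten as
\begin{equation}\label{eq lines}
\zo_\tau\overline{\zo}_\tau=(z-\tau)(xy-z-\tau)\qquad\text{for }\tau\in\{0,2,-2\}.
\end{equation}

For $z\ge3$, define
\[\zl=\zl(z)=\frac{z+\sqrt{z^2-4}}2,\qquad \zk=\zk(z)=\frac{z}{\sqrt{z^2-4}},\qquad s=s(z)=\frac2{\sqrt{z^2-4}}.\]
The \emph{amplitudes} of a trace triple $(x,y,z)$ are
\[A=\frac{x\zl-y}{\zl-\zl^{-1}},\qquad B=\frac{y-x\zl^{-1}}{\zl-\zl^{-1}}.\]
They are conjugate in the quadratic field $\QQ(\zl)$ and satisfy
\begin{equation}\label{eq AB}
x=A+B,\qquad y=A\zl^{-1}+B\zl,\qquad AB=\zk^2.
\end{equation}
In particular, they are positive. Interchanging $x$ and $y$ replaces $A$ by $B\zl$.

Mutating alternately in the first two entries produces the sequence
\begin{equation}\label{eq tj}
t_j=A\zl^{-j}+B\zl^j,\qquad t_0=x,\quad t_1=y,\quad t_{j+1}=zt_j-t_{j-1}.
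\end{equation}
Thus $\zl=\lim t_j/t_{j-1}$ is the limit $\zb$ of \cite[section 7]{CS}, evaluated at $(a,b,m)$.

\subsection{Closed curves and traces}\label{sect traces}
The fundamental group of the once-punctured torus is a free group with basis $(\xi,\zg)$. An element is \emph{primitive} if it belongs to some basis. For integers $n\ge1$ and $k$, let
\[ w_{n,k}=\xi\zg^{-k_1}\xi\zg^{-k_2}\cdots\xi\zg^{-k_n},\qquad k_j=\lfloor jk/n\rfloor-\lfloor (j-1)k/n\rfloor.\]
We need three classical facts, see \cite{Go} for the first and \cite{Ni,OZ} for the other two.
\begin{itemize}
\item[(F1)] For every element $w$ there is a polynomial in $\ZZ[x,y,z]$ that gives the trace of $w$ in every representation in $SL_2(\CC)$, where $x=\tr\xi$, $y=\tr\xi\zg^{-1}$, $z=\tr\zg$. For the commutator of $\xi$ and $\zg$ it is $x^2+y^2+z^2-xyz-2$.
\item[(F2)] The commutators of any two bases are conjugate up to inversion.
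\item[(F3)] If $\gcd(n,k)=1$, then $w_{n,k}$ is primitive, and every primitive element with the same homology class $n\xi-k\zg$ is conjugate to it.
\end{itemize}
We denote the trace polynomial of $w_{n,k}$ by $\vt_{n,k}\in\ZZ[x,y,z]$. By (\ref{eq AB}) and $\zk^2-s^2=1$, a trace triple is realized by the representation
\begin{equation}\label{eq rep}
\xi\mapsto\begin{pmatrix}A&s\\ s&B\end{pmatrix},\qquad \zg\mapsto\begin{pmatrix}\zl&0\\0&\zl^{-1}\end{pmatrix}.
\end{equation}

\begin{example}
We have $\vt_{1,0}=x$, $\vt_{1,1}=y$, $\vt_{2,1}=xy-z$, $\vt_{3,1}=x\vt_{2,1}-y$ and $\vt_{5,2}=\vt_{2,1}\vt_{3,1}-x$. The Markov triple $(5,13,194)$ has trace triple $(15,39,582)$, and there these polynomials take the values $15,39,3,6,3$. So a polynomial of high degree can have a very small value.
\end{example}

\subsection{Diophantine approximation}
For each prime $p$ we fix an extension of $|\cdot|_p$ to $\QQ(i)$, with $|p|_p=1/p$. We write $\|\cdot\|$ for the maximum norm. The next statement is a case of the Subspace Theorem of Schmidt and Schlickewei.

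\begin{thm}\cite{Schl,Bi}\label{thm subspace}
Let $S$ be a finite set of primes and $\delta>0$. For each $v\in S\cup\{\infty\}$, let $L_{v,1},\ldots,L_{v,D}$ be linearly independent linear forms in $D$ variables with coefficients in $\QQ(i)$. Then the nonzero $\mathbf{u}\in\ZZ^D$ with
\[\prod_{v\in S\cup\{\infty\}}\ \prod_{j=1}^D|L_{v,j}(\mathbf u)|_v\le\|\mathbf u\|^{-\delta}\]
lie in finitely many proper subspaces of $\QQ^D$.
\end{thm}

We also use Baker's theorem on linear forms in logarithms.

\begin{thm}\cite[Theorem 3.1]{Bak}\label{thm baker}
Let $a_1,\ldots,a_r$ be positive real algebraic numbers. There is a constant $C$ such that, for all $T\ge2$ and all integers $b_j$ with $|b_j|\le T$, the number $|a_1^{b_1}\cdots a_r^{b_r}-1|$ is either zero or at least $T^{-C}$.
\end{thm}

\section{The Laurent polynomial of a closed curve}\label{sect exp}
In this section we write $\vt_{n,k}$ as a Laurent polynomial in the amplitude, and we compare two such Laurent polynomials.

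The sequence $k_j$ has period $n$. For a nonempty proper subset $J$ of $\ZZ/n\ZZ$, let $r(J)$ be the number of maximal cyclic intervals in $J$, and let $\delta(J)=\sum_{j\in J}(k_j-k/n)$.

\begin{definition}
For $z\ge3$, define
\[\Theta_{n,k,z}(Y)=\zk^n(Y^n+Y^{-n})+\sum_{J}s^{2r(J)}\zk^{n-2r(J)}\zl^{2\delta(J)}\,Y^{n-2|J|},\]
where $J$ runs over the nonempty proper subsets of $\ZZ/n\ZZ$.
\end{definition}

\begin{lem}\label{lem exp}
\begin{itemize}
\item[\textup{(a)}] For every trace triple, $\vt_{n,k}(x,y,z)=\Theta_{n,k,z}(Y)$ with $Y=A\zl^{-k/n}/\zk$.
\item[\textup{(b)}] The coefficients in the sum over $J$ are $O(\zl^{-2/n})$.
\item[\textup{(c)}] Let $n\ge2$ and $\gcd(n,k)=1$, and let $0<k^*<n$ be the inverse of $k$ modulo $n$. Then, coefficient by coefficient,
\[\Theta_{n,k,z}(Y)=Y^n+Y^{-n}+4\zl^{-2/n}Y^{n-2k^*}+O(\zl^{-4/n}).\]
\end{itemize}
The implied constants depend only on $n$.
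\end{lem}

\begin{proof}
Expand the trace of $w_{n,k}$ in the representation (\ref{eq rep}), and let $J$ record the factors $\zg^{-k_j}$ in which the second diagonal entry is used. This gives
\begin{equation}\label{eq states}
\vt_{n,k}=\zl^{-k}A^n+\zl^kB^n+\sum_J s^{2r(J)}A^{n-|J|-r(J)}B^{|J|-r(J)}\zl^{-k+2\sum_{j\in J}k_j}.
\end{equation}
Substituting $A=\zk Y\zl^{k/n}$ and $B=\zk Y^{-1}\zl^{-k/n}$ yields (a).

For an interval $J=\{j+1,\ldots,j+l\}$, the number $\delta(J)$ is the difference of fractional parts $\{jk/n\}-\{(j+l)k/n\}$. It is therefore a multiple of $1/n$ and at most $1-1/n$. Since $s=2\zl^{-1}(1+O(\zl^{-2}))$ and $\zk=1+O(\zl^{-2})$, the coefficient of an arbitrary $J$ is $O(\zl^{-2r(J)/n})$. This proves (b). In the situation of (c), the value $1-1/n$ is attained only when $jk\equiv-1$ and $lk\equiv1 \pmod n$. This singles out one interval, of length $k^*$, and all other $J$ contribute $O(\zl^{-4/n})$.
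\end{proof}

\begin{example}\label{ex small}
We have $\Theta_{1,k,z}=\zk(Y+Y^{-1})$, whose critical values on $\CC^\times$ are the irrational numbers $\pm2\zk$. For odd $k$, we have $\Theta_{2,k,z}=\zk^2(Y^2+Y^{-2})+s^2z$, whose critical values are $2z/(z-2)$ and $-2z/(z+2)$.
\end{example}

\begin{lem}\label{lem rigid}
Let $c$ and $c'$ be entries of trace triples.
\begin{itemize}
\item[\textup{(a)}] If $\zk(c)^{2n}=\zk(c')^{2n'}$ with $n,n'\ge1$, then $n=n'$ and $c=c'$.
\item[\textup{(b)}] If $\Theta_{n,k,c}=\Theta_{n,k',c}$, where $0\le k,k'<n$ are coprime to $n$, then $k=k'$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The number $\zk(c)^2=c^2/(c^2-4)$ has $3$-adic valuation $2$. Hence $n=n'$, and then $c=c'$.

(b) We may assume $n\ge3$. Let $p=k/n$, $p'=k'/n$ and $t=2\log\zl(c)$, and define $q(p)=(1-p)e^{-pt}+pe^{(1-p)t}$. Up to the factor $ns^2\zk^{n-2}$, the coefficients of $Y^{n-2}$ and $Y^{2-n}$ in $\Theta_{n,k,c}$ are $q(p)$ and $q(1-p)$. Their product is $1+p(1-p)(c^2-4)$, so $p'=p$ or $p'=1-p$. In the second case $q(p)=q(1-p)$, which means
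\[\frac{\sinh(pt)}{p}=\frac{\sinh((1-p)t)}{1-p}.\]
Since $\sinh(u)/u$ is strictly increasing for $u>0$, we get $p=1/2=p'$.
\end{proof}

The next lemma interchanges the roles of the curves $\zg$ and $w_{n,k}$.

\begin{lem}\label{lem change}
Let $\gcd(n,k)=1$, let $(x,y,z)$ be a trace triple, and put $c=\vt_{n,k}(x,y,z)$. Then there are a trace triple $(x_1,y_1,c)$, with first amplitude $A_1$, and an integer $0\le l<n$ coprime to $n$ with the following properties.
\begin{itemize}
\item[\textup{(a)}] We have $z=\Theta_{n,l,c}(Y)$, where $Y=A_1\zl(c)^{-l/n}/\zk(c)$, and $Y\ge1$.
\item[\textup{(b)}] Each of the two triples is given by integer polynomials in the other, taken from a finite list that depends only on $(n,k)$.
\item[\textup{(c)}] If $x,y\le z$, then the set $\{x,y\}$ is determined by $(x_1,y_1,c)$, $n$ and $l$.
\end{itemize}
\end{lem}

\begin{proof}
Complete $\zg_1=w_{n,k}$ to a basis $(\xi_1,\zg_1)$. After inverting $\xi_1$ if necessary, the homology class of $\zg$ is $n\xi_1-l\zg_1$ with $l$ coprime to $n$. Let $x_1=\tr\xi_1$ and $y_1=\tr\xi_1\zg_1^{-1}$. By (F1) and (F2), $(x_1,y_1,c)$ is an integer solution of (\ref{eq markov}). It is positive, because (F3) and (\ref{eq states}) show that all primitive elements have positive trace. By (F3) we have $z=\vt_{n,l}(x_1,y_1,c)=\Theta_{n,l,c}(Y)$.

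Inverting $\zg_1$ interchanges the two amplitudes and changes the sign of $l$, so it replaces $Y$ by $1/Y$. Replacing $\xi_1$ by $\xi_1\zg_1^{-j}$ multiplies $A_1$ by $\zl(c)^{-j}$ and replaces $l$ by $l-nj$, so it preserves $Y$. Hence one of two bases, both depending only on $(n,k)$, gives $Y\ge1$ and $0\le l<n$. This proves (a), and (b) follows from (F1).

In terms of the basis $(\xi_1,\zg_1)$, the data in (c) determine all traces and the conjugacy class of $\zg$. So they determine $z$ and the set of traces of the elements that form a basis with $\zg$. By (F3) this is the set of all $t_j$ in (\ref{eq tj}). The sequence $t_j$ is convex, and $t_2=zy-x$ and $t_{-1}=zx-y$ both exceed $z$. Thus $x$ and $y$ are its only terms that are at most $z$.
\end{proof}

We now come to the main result of this section.

\begin{thm}\label{thm irr}
Fix coprime pairs $(n,k)$ and $(n',k')$. Let $c\ne c'$ be entries of trace triples, and write $\Theta=\Theta_{n,k,c}$ and $\Theta'=\Theta_{n',k',c'}$. If $\max(c,c')$ is large enough, then the polynomial
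\[Y^n(Y')^{n'}\big(\Theta(Y)-\Theta'(Y')\big)\]
is irreducible in $\CC[Y,Y']$.
\end{thm}

\begin{proof}
The maps $\Theta,\Theta'\colon\CC^\times\to\CC$ are connected branched coverings of degrees $2n$ and $2n'$. Let $V$ be the union of their sets of critical values. The polynomial is squarefree and has no factor that depends on only one variable. So it is irreducible if and only if $\pi_1(\CC\setminus V)$ acts transitively on the product of the two fibres. Suppose that this fails for a sequence of pairs $(c,c')$ with $\max(c,c')\to\infty$. We may assume that each of $c,c'$ is constant or tends to infinity.

The two maps must have a common critical value. Otherwise a simple loop around one point of $V$ always acts trivially on one of the fibres, and the group acts as a product of two transitive groups. By Example \ref{ex small}, this excludes the case $n,n'\le2$.

If $c\to\infty$, then $\Theta$ has $2n$ simple critical points, one near $e^{\pi ij/n}$ for each $j\in\ZZ/2n\ZZ$. For $n\ge2$, Lemma \ref{lem exp}(c) shows that the critical values are
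\begin{equation}\label{eq crit}
v_j=(-1)^j\big(2+4\zl(c)^{-2/n}e^{-2\pi ijk^*/n}\big)+O(\zl(c)^{-4/n}).
\end{equation}
For every $n\ge1$, they tend to $\pm2$ without being equal to $\pm2$. Hence $c'$ cannot be constant. By symmetry, both $c$ and $c'$ tend to infinity, and we may assume $n\ge3$. Then (\ref{eq crit}) gives
\begin{equation}\label{eq apart} v_j\ne v_{j+2}\quad\text{for all }j.\end{equation}
We denote the critical values of $\Theta'$ by $v'_{j'}$.

Next we describe the monodromy, with base point $0$. Label the zero of $\Theta$ near $e^{\pi i(j+1/2)/n}$ by $j+\frac12$. Under $Y^n+Y^{-n}$, the preimage of the closed disc of radius $3$ around $2$, or around $-2$, consists of $n$ discs. Each of them is mapped with degree two and contains one critical point $j$ together with the two zeros $j\pm\frac12$. This persists for the small perturbation $\Theta$. The fundamental group is generated by simple loops, each of which stays in one of the two discs of radius $3$ and encircles one point $v\in V$. Such a loop acts as the product of the transpositions $(j-\frac12,j+\frac12)$ over all $j$ with $v_j=v$. The same holds for $\Theta'$.

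Tile the torus $\RR/2n\ZZ\times\RR/2n'\ZZ$ by unit squares with centers $(j,j')\in\ZZ^2$. The vertices form the product of the two fibres. Call a square \emph{black} if $j\equiv j'\pmod 2$, so that every edge belongs to exactly one black square. Fix an orbit, and call an edge \emph{cut} if exactly one of its endpoints lies in this orbit. Cut edges exist, since the action is not transitive. If a black square has $v_j\ne v'_{j'}$, then its four vertices lie in one orbit. If it has $v_j=v'_{j'}$, then opposite vertices lie in the same orbit, and so either none or all of its edges are cut. We call a black square \emph{cut} if its edges are cut. Thus every cut square satisfies $v_j=v'_{j'}$.

Let $(j,j')$ be a cut square. The adjacent square $(j+1,j')$ has an even number of cut edges, so one of $(j+2,j')$, $(j+1,j'+1)$, $(j+1,j'-1)$ is cut. The first is excluded by (\ref{eq apart}). It follows that every column contains a cut square, so that every $v_j$ is a critical value of $\Theta'$. There are at least four different $v_j$, and therefore $n'\ge3$ and $v'_{j'}\neq v'_{j'+2}$ for all $j'$.

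The same argument now applies on all four sides of a cut square. On each side at least one of the two diagonal neighbors is cut, and they cannot both be cut, by (\ref{eq apart}) and its analogue for $\Theta'$. So a cut square has exactly two cut diagonal neighbors, and they are opposite to each other. Hence there is a whole diagonal of cut squares. That is, there are $\sigma=\pm1$ and an even integer $j_0$ such that
\[v_j=v'_{j_0+\sigma j}\quad\text{for all }j\in\ZZ.\]

Consider the Laurent polynomials $\Theta(T^{n'})$ and $\Theta'(e^{\pi ij_0/n'}T^{\sigma n})$. Both are small perturbations of $T^{nn'}+T^{-nn'}$, and both have the critical value $v_j$ at the critical point near $e^{\pi ij/(nn')}$. By the above description they have the same monodromy. They therefore differ by an automorphism $T\mapsto uT^{\pm1}$ of $\CC^\times$. Such a substitution preserves the product of the two extreme coefficients, so $\zk(c)^{2n}=\zk(c')^{2n'}$. Lemma \ref{lem rigid}(a) gives $c=c'$, a contradiction.
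\end{proof}

\section{Sequences of Markov triples}\label{sect seq}
Our theorems will be proved by contradiction, starting from a sequence of counterexamples. Throughout this section, $(x_\nu,y_\nu,z_\nu)_{\nu\in\mathbb N}$ is a sequence of trace triples with $x_\nu,y_\nu\le z_\nu$ and $z_\nu\to\infty$.

\subsection{The degree of a sequence}
To avoid passing to subsequences repeatedly, we fix a nonprincipal ultrafilter on $\mathbb N$. A statement holds for \emph{most} $\nu$ if it holds on a set in the ultrafilter, and limits are taken along the ultrafilter. Let $\sC$ be the algebraically closed field of complex sequences, where two sequences are identified if they agree for most $\nu$. We regard $x,y,z,\zl,\zk,A,B$ as elements of $\sC$. The \emph{degree} of $F\in\sC$ is
\[\deg F=\lim\frac{\log|F_\nu|}{\log z_\nu}\in[-\infty,\infty].\]

Let $\calo$ be the ring of sequences of Gaussian integers of degree less than $\infty$. Its nonzero elements have degree at least $0$. Define
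\[R=\{F/G\mid F,G\in\calo,\ \deg G=0\},\qquad K=\{F\in R\mid \deg F\le0\}.\]
Then $K$ is a field containing $\QQ(i)$, and $R$ is a $K$-algebra. Both are stable under complex conjugation. One should think of $K$ as the field of numbers of height $z^{o(1)}$.

All sequences considered below are algebraic over the fraction field of $\calo$. On the field of such sequences, $-\deg$ is a real valuation. It is trivial on $K$, and hence on the algebraic closure $\overline K$ of $K$ in $\sC$. In particular, a nonzero element of nonzero degree, such as $z$, is transcendental over $K$.

\begin{lem}\label{lem R}
\begin{itemize}
\item[\textup{(a)}] A nonzero element of $R$ has degree at least $0$.
\item[\textup{(b)}] A sequence of rational numbers that is integral over $R$ lies in $R$.
\item[\textup{(c)}] Let $V$ be the $K$-span of finitely many elements of $R$ of degree less than $2$. Then $\dim_KV\le2\dim_{K(z)}K(z)V$.
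\end{itemize}
\end{lem}

\begin{proof}
Part (a) is clear. In (b), after multiplication by an element of $\calo$ of degree $0$ the sequence is integral over $\calo$. Then most of its terms are Gaussian integers and its degree is less than $\infty$. For (c), the $K[z]$-module $W$ generated by $V$ is free of rank $\dim_{K(z)}K(z)V$. By (a), the nonzero elements of $z^2W$ have degree at least $2$, so $V$ injects into $W/z^2W$.
\end{proof}

We call $\za=\deg A$ the \emph{slope} of the sequence. We have $\deg\zl=1$, $\deg\zk=0$ and $\deg B=-\za$. Since $A\le x$ and $B\zl\le y$, it follows that $0\le\za\le1$. By Lemma \ref{lem exp}(b), every $Y\ne0$ satisfies
\begin{equation}\label{eq trop}
\deg\Theta_{n,k,z}(Y)\le n\,|\deg Y|,\quad\text{with equality if }\deg Y\ne0.
\end{equation}
In particular,
\begin{equation}\label{eq small}
\deg\vt_{n,k}(x,y,z)\le|n\za-k|.
\end{equation}

\subsection{Small polynomials}
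Let $E$ be one of the fields $\QQ(i)$ and $K$, and let $\cala=E[x,y,z]$ be the subring of $R$ generated over $E$ by our sequences. For $\tau\in\{0,2,-2\}$, $\zo\in\{\zo_\tau,\overline\zo_\tau\}$ and $h\ge1$, put
\[\cala_{\zo,h}=\cala[1/\zo]\big/(z-\tau)^h.\]
By (\ref{eq lines}), inverting $\zo$ removes one of the two lines in the fibre $z=\tau$. The next proposition says that our small polynomials lose about half of their rank near the remaining line.

\begin{prop}\label{prop half}
There is a constant $C\ge0$, depending only on the sequence and on $E$, with the following property. For all $\theta>1/2$ and $H\ge1$ there are $\rho\ge1$ and $F_1,\ldots,F_\rho\in\ZZ[x,y,z]\subset\cala$ such that
\begin{itemize}
\item[\textup{(a)}] $F_1,\ldots,F_\rho$ are linearly independent over $E(z)$;
\item[\textup{(b)}] as sequences, they satisfy $\deg F_l\le C$;
\item[\textup{(c)}] for each of the six choices of $\zo$ and each $h\le H$, their images in $\cala_{\zo,h}$ lie in an $E[z]$-submodule generated by at most $\theta\rho$ elements.
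\end{itemize}
\end{prop}

\begin{proof}
Write $t=z-\tau$. Since $t$ is nilpotent in $\cala_{\zo,h}$, elements whose images span $\cala_{\zo,1}$ over $E$ generate $\cala_{\zo,h}$ over $E[z]$. The transcendence degree of $\cala$ over $E$ is one or two.

Suppose first that it is one. Let $F_1,\ldots,F_\rho$ be monomials that form a basis of $E(x,y,z)$ over $E(z)$. They do not depend on $\theta$ and $H$, so (a) and (b) hold. Any $\rho+1$ elements of $\cala$ satisfy a linear relation over $E[z]$ whose coefficients are not all divisible by $t$. Thus $\dim_E\cala/t\cala\le\rho$. The algebra $\cala/t\cala$ is a product of local algebras, and $\cala_{\zo,1}$ is the product of those factors in which $\zo$ is a unit. By (\ref{eq lines}), $\zo$ and $\overline\zo$ are never units in the same factor. Complex conjugation shows that $\cala_{\zo,1}$ and $\cala_{\overline\zo,1}$ have the same dimension, which is therefore at most $\rho/2$. This proves (c).

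Now suppose that the transcendence degree is two. For a large integer $N$, we take the $\rho=2N+1$ elements
\[1,\qquad \vt_{n,\lfloor n\za\rfloor},\qquad \vt_{n,\lfloor n\za\rfloor+1}\qquad(1\le n\le N).\]
By (\ref{eq small}), condition (b) holds with $C=1$. The amplitude $A$ is transcendental over $E(\zl)$. By (\ref{eq states}), $\vt_{n,k}$ is a Laurent polynomial in $A$ over $E(\zl)$ with extreme terms $\zl^{-k}A^n$ and $\zk^{2n}\zl^kA^{-n}$. For two consecutive values of $k$, the vectors $(\zl^{-k},\zl^k)$ are linearly independent. Looking at the largest $n$ in a linear relation, we obtain (a).

The ring $\cala$ is now the coordinate ring of the surface (\ref{eq markov}), so it is a free $E[z]$-module with basis $y^j,xy^j$, $j\ge0$. The polynomials of total degree at most $N$ in $x,y$ form the direct summand $W_N$ with basis $y^j$ $(j\le N)$ and $xy^j$ $(j<N)$. By (\ref{eq states}), $\vt_{n,k}$ is a polynomial of total degree at most $n$ in $A,B$, and hence in $x,y$, with coefficients in $\QQ(\zl)$. Averaging over $\zl\mapsto\zl^{-1}$, we may take the coefficients in $\QQ(z)$. Thus our elements lie in $\cala\cap E(z)W_N=W_N$.

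In $\cala_{\zo,1}$ we have $\overline\zo=0$. Hence $x$ is a linear polynomial in $y$ there, and $\zo$ equals $\pm2iy$ if $\tau=0$, and $\pm4i$ otherwise. So $\cala_{\zo,H}$ is generated over $E[z]$ by the powers of $y$, where for $\tau=0$ the element $y$ is a unit and negative powers are allowed. In particular, $x$ is a combination of powers $y^j$ with $|j|\le C_H$, for some $C_H$ independent of $N$. The image of $W_N$ then lies in the module generated by the powers $y^j$ with $-C_H\le j\le N+C_H$. For large $N$ we have $N+2C_H+1\le\theta(2N+1)$, and (c) follows.
\end{proof}

\section{The greatest prime factor}\label{sect gpf}
We now combine Proposition \ref{prop half} with the Subspace Theorem.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\sigma=1/2+\ze$. If the theorem fails, there is a sequence as in section \ref{sect seq} with $[z(z^2-4)]_S\gg z^\sigma$. All estimates in this proof hold for most $\nu$, with constants independent of $\nu$.

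For $p\in S$, choose $\tau_p\in\{0,2,-2\}$ such that $|z-\tau_p|_p$ is minimal. Let $\zo^{(p)}$ be one of $\zo_{\tau_p},\overline\zo_{\tau_p}$ with the larger $p$-adic absolute value. These choices are the same for most $\nu$. The other two values of $\tau$ satisfy $|z-\tau|_p\ge|4|_p$, and so
\begin{equation}\label{eq Spart}
\prod_{p\in S}|z-\tau_p|_p\ll z^{-\sigma}.
\end{equation}
Moreover $|\zo^{(p)}|_p\ge|12|_p$. Indeed, $\zo_{\pm2}-\overline\zo_{\pm2}=4i$, while the sum and the difference of $\zo_0$ and $\overline\zo_0$ are $2x$ and $2iy$, and $\gcd(x,y)=3$.

Let $C$ be the constant of Proposition \ref{prop half} for $E=\QQ(i)$. Choose $\theta$ with $1/2<\theta<\sigma$, and then an integer $d$ so large that
\begin{equation}\label{eq d}
\frac{d^2}2+(C+1)d-\sigma\Big(\frac{d^2}{2\theta}-d\Big)\le-2.
\end{equation}
Let $F_1,\ldots,F_\rho$ be given by the proposition for $\theta$ and $H=\lfloor d/\theta\rfloor$. The $D=d\rho$ elements $z^jF_l$, with $0\le j<d$, form a basis of a $\QQ(i)$-vector space $V\subset\cala$. They are also the coordinates of a sequence of vectors $\mathbf u\in\ZZ^D$. Every element of $V$ is a linear form in $\mathbf u$ with coefficients in $\QQ(i)$.

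At the infinite place we take the coordinate forms. Since $|F_l|\le z^{C+1}$, we have
\begin{equation}\label{eq arch}
\prod_{j=1}^D|L_{\infty,j}(\mathbf u)|\le z^{\rho(d^2/2+(C+1)d)},\qquad\|\mathbf u\|\le z^{d+C}.
\end{equation}

Let $p\in S$. For $1\le h\le H$, let $V_h$ be the kernel of $V\to\cala_{\zo^{(p)},h}$, and let $V_0=V$. Proposition \ref{prop half}(c) gives $\dim V_h\ge\rho(d-\theta h)$. If $G\in V_h$, then $(\zo^{(p)})^eG=(z-\tau_p)^hG^*$ for some $e\geq 0$ and some fixed polynomial $G^*$ in $x,y,z$ over $\QQ(i)$. Hence $|G|_p\ll|z-\tau_p|_p^h$. Choose a basis $L_{p,1},\ldots,L_{p,D}$ of $V$ that contains a basis of each $V_h$, and let $h_j$ be maximal with $L_{p,j}\in V_{h_j}$. Then
\[\sum_{j=1}^Dh_j=\sum_{h=1}^H\dim V_h\ge\rho\sum_{h=1}^H(d-\theta h)\ge\rho\Big(\frac{d^2}{2\theta}-d\Big),\]
and therefore
\[\prod_{j=1}^D|L_{p,j}(\mathbf u)|_p\ll|z-\tau_p|_p^{\rho(d^2/(2\theta)-d)}.\]

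By (\ref{eq Spart}), (\ref{eq d}) and (\ref{eq arch}), the product over all places in $S\cup\{\infty\}$ is $O(z^{-2})$. It is thus at most $\|\mathbf u\|^{-1/(d+C)}$ for most $\nu$. Theorem \ref{thm subspace} shows that $\mathbf u$ lies in one proper subspace of $\QQ^D$ for most $\nu$. This is a nontrivial linear relation among the elements $z^jF_l$, which contradicts Proposition \ref{prop half}(a).
\end{proof}

The corollary in the introduction follows by taking for $S$ the set of all primes below a given bound.

\section{Two triples with the same maximum}\label{sect two}
From now on, $(x,y,z)$ and $(x',y',z)$ are two sequences as in section \ref{sect seq} with the same last entry, and $\{x_\nu,y_\nu\}\ne\{x'_\nu,y'_\nu\}$ for all $\nu$. We write $A',B',\za'$ for the amplitudes and the slope of the second sequence. The goal of this section is the following result.

\begin{thm}\label{thm indep}
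The fields $K(x,y,z)$ and $K(x',y',z)$ are linearly disjoint over $K(z)$.
\end{thm}

The proof depends on whether the slopes are rational. We use the standard fact that a regular field extension is linearly disjoint from every extension that is algebraically independent of it \cite[Chapter VIII, section 4]{La}. The function field of a smooth conic is regular over its ground field.

\subsection{Irrational slopes}
If $\za$ is irrational, then different monomials in $\zl$ and $A$ have different degrees. So $\zl$ and $A$ are algebraically independent over $K$, and $K(x,y,z)$ is the function field of the smooth conic (\ref{eq markov}) over $K(z)$.

\begin{lem}\label{lem irrational}
If $\za$ and $\za'$ are irrational, then $A$ and $A'$ are algebraically independent over $K(\zl)$.
\end{lem}

\begin{proof}
Suppose not. Let $\Omega$ be the algebraic closure of $K(z)$ in $\sC$. Then $\Omega(A,A')$ is a function field in one variable over $\Omega$, in which $A$ and $A'$ are nonconstant. Choose a place of this function field and a uniformizer. For $F\ne0$, let $e(F)\in\ZZ$ be the order of the pole of $F$, and let $\ell(F)\in\Omega^\times$ be its leading coefficient. Choose also a function $v\colon\Omega^\times\to\RR$ such that $-v$ is a valuation that is trivial on $K$. Put
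\[w(F)=\big(e(F),v(\ell(F))\big)\in\RR^2.\]
Then $-w$ is a valuation for the lexicographic order, and it is trivial on $K$. Hence elements with different values of $w$ are linearly independent over $K$. Let
\[G_n=\vt_{n,\lfloor n\za\rfloor}(x,y,z),\qquad G'_n=\vt_{n,\lfloor n\za'\rfloor}(x',y',z).\]

\emph{Claim.} If $w(G_n)=n\mathbf a+O(1)$ and $w(G'_n)=n\mathbf a'+O(1)$ as $n\to\infty$, then the vectors $\mathbf a,\mathbf a'\in\RR^2$ are linearly dependent.

Otherwise, $w$ takes $\gg N^2$ different values on the products $G_nG'_{n'}$ with $n,n'\le N$, and so their $K$-span has dimension $\gg N^2$. These products lie in $R$ and have degree less than $2$, by (\ref{eq small}). They are $K(\zl)$-linear combinations of the monomials $A^j(A')^{j'}$ with $|j|,|j'|\le N$. Since $A$ and $A'$ satisfy a polynomial relation, these monomials span a space of dimension $O(N)$ over $K(\zl)$, and hence over $K(z)$. This contradicts Lemma \ref{lem R}(c) and proves the claim.

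Let $e=e(A)$ and $e'=e(A')$. If $e\ne0$, then one of the first two terms of (\ref{eq states}) has a pole of higher order than all the other terms. Therefore
\begin{equation}\label{eq a}
\mathbf a=w(A)-\za w(\zl)\ \text{ if }e>0,\qquad \mathbf a=w(B)+\za w(\zl)\ \text{ if }e<0.
\end{equation}
The same formulas hold for $\mathbf a'$.

We first take $v=\deg$, whose values on $\Omega^\times$ are rational. Let $\zb=\deg\ell(A)$, so that $\zb\neq\za$. If $e\ne0$, then $\mathbf a=\pm(e,\zb-\za)$. If $e=0$, then the value of $G_n$ at our place is obtained by substituting $\ell(A)$ for $A$. By (\ref{eq trop}), this value has degree $|n\zb-\lfloor n\za\rfloor|$ for large $n$, and so $\mathbf a=(0,|\zb-\za|)\ne0$. The claim now shows that $e$ and $e'$ are both zero or both nonzero, and that in the second case
\[\za'-\frac{e'}e\,\za\in\QQ.\]
As $\za$ is irrational, the ratio $e'/e$ is the same at all zeros and poles of $A$. Interchanging $x'$ and $y'$ changes its sign, so we may assume that it equals $p/q$ with coprime positive integers $p,q$. Then $\psi=(A')^q/A^p$ has neither zeros nor poles, and thus $\psi\in\Omega$.

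Now let $v$ be arbitrary. At a zero or a pole of $A$, the claim gives $q\mathbf a'=p\mathbf a$. Using (\ref{eq a}) once at a pole and once at a zero, we find
\begin{equation}\label{eq psi}
v(\psi)=(q\za'-p\za)\,v(\zl),\qquad v\big((B')^q/B^p\big)=-(q\za'-p\za)\,v(\zl).
\end{equation}
Since $AB=A'B'=\zk^2$, the sum of these equations is $(q-p)\,v(\zk^2)=0$. If $v(z)<0$, then $v(\zk^2)=2v(z)\ne0$. Hence $p=q=1$ and $\psi=A'/A$. Furthermore, if $v(z)\le0$, then $v(\zl)=0$, and so $v(\psi)=0$ by (\ref{eq psi}). This means that $\psi$ and $\psi^{-1}$ are integral over $K[z]$.

Finally, consider the sequence of rational numbers $U=(xy'-x'y)/z^2$. By (\ref{eq AB}),
\[U=\frac{(AB'-A'B)(\zl-\zl^{-1})}{z^2}=\frac{\psi^{-1}-\psi}{\sqrt{z^2-4}}.\]
Lemma \ref{lem R}(b) gives $(z^2-4)U^2\in R$, and clearly $z^4U^2\in R$. Since $z^4-(z^2+4)(z^2-4)=16$, we get $U^2\in R$. On the other hand, $\deg U\le|\za'-\za|-1<0$. Thus $U=0$. As $\psi$ is positive, it follows that $A=A'$, and so $(x,y)=(x',y')$. This is a contradiction.
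\end{proof}

\subsection{Rational slopes}\label{sect rational}
Suppose that $\za=k/n$ in lowest terms. By (\ref{eq small}), the sequence of positive integers $c=\vt_{n,k}(x,y,z)$ lies in $K$. We apply Lemma \ref{lem change} term by term. The integer $l$ and the polynomials in part (b) of that lemma are the same for most $\nu$. Therefore $K(x,y,z)=K(x_1,y_1)$ is the function field of the smooth conic $x_1^2+y_1^2+c^2=cx_1y_1$ over $K$. After extending the constants to $\overline K$, it becomes the field $\overline K(Y)$, in which $z=\Theta_{n,l,c}(Y)$. Hence
\begin{equation}\label{eq 2n}
[K(x,y,z):K(z)]=[\overline K(Y):\overline K(z)]=2n.
\end{equation}

Write $\eta=\zl(c)$, and let
\[\chi=\zk(c)^nY^n=A_1^n\eta^{-l}\]
be the leading term of $\Theta_{n,l,c}(Y)$. The coefficients of $\Theta_{n,l,c}$ lie in $\overline K$, and $Y\ge1$. It follows that $\deg Y=1/n$ and
\begin{equation}\label{eq chi}
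\deg\chi=1,\qquad\deg(z-\chi)<1.
\end{equation}
Term by term, $\chi$ lies in the quadratic field $\QQ(\eta)$, and $(c^2-4)^n\chi$ is an algebraic integer. The conjugate of $\chi$ is $\zk(c)^nY^{-n}$. So for most $\nu$, the number $\chi$ is irrational and has norm $\zk(c)^{2n}$.

If $\za'$ is rational, we define $n',c',l',Y',\eta',\chi'$ in the same way.

\begin{lem}\label{lem rational}
If $\za$ and $\za'$ are rational, then $c\ne c'$, and $\max(c,c')$ tends to infinity along the ultrafilter.
\end{lem}

\begin{proof}
Otherwise $c=c'$, or else $c$ and $c'$ are both constant for most $\nu$. By (\ref{eq chi}), the element $\Delta=\chi/\chi'-1$ has negative degree. We show that $\Delta=0$ in both cases.

Suppose that $c=c'$. Then $\Delta$ lies in $\QQ(\eta)$ term by term. Its conjugate is $\zk(c)^{2n-2n'}\chi'/\chi-1$, which has degree at most $0$. Since $1/\chi'$ is the conjugate of $\chi'$ divided by $\zk(c)^{2n'}$, the product of $\Delta$ with a fixed power of $c(c^2-4)$ is an algebraic integer. So the norm of $\Delta$ is an element of $R$ of negative degree, and $\Delta=0$.

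Suppose that $c$ and $c'$ are constant. Then $A_1(\eta-\eta^{-1})=x_1\eta-y_1$ is an algebraic integer of norm $-c^2$ in a fixed real quadratic field. There are finitely many such integers up to powers of $\eta$. Hence $\chi=u\eta^j$ and $\chi'=u'(\eta')^{j'}$ for most $\nu$, with fixed positive algebraic numbers $u,u'$ and with $j,j'=O(\log z)$. If $\Delta\neq0$, then Theorem \ref{thm baker} gives $|\Delta|\ge(\log z)^{-O(1)}$, which contradicts $\deg\Delta<0$.

Thus $\chi=\chi'$. Taking norms and using Lemma \ref{lem rigid}(a), we get $n=n'$ and $c=c'$, and then $Y=Y'$. So $\Theta_{n,l,c}(Y)=z=\Theta_{n,l',c}(Y)$. Since $Y$ is transcendental over $\overline K$, the two Laurent polynomials are equal, and Lemma \ref{lem rigid}(b) yields $l=l'$. The two triples provided by Lemma \ref{lem change} now have the same amplitudes, so they coincide. Part (c) of that lemma gives $\{x,y\}=\{x',y'\}$, a contradiction.
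\end{proof}

\begin{proof}[Proof of Theorem \ref{thm indep}]
Suppose first that one of the slopes, say $\za$, is irrational. Then $K(x,y,z)$ is regular over $K(z)$, and it suffices to show that the two fields are algebraically independent over $K(z)$. If $\za'$ is irrational, this follows from Lemma \ref{lem irrational}. If $\za'$ is rational, it holds because $K(x',y',z)$ is algebraic over $K(z)$, by (\ref{eq 2n}).

Now suppose that both slopes are rational. By Lemma \ref{lem rational} and Theorem \ref{thm irr}, the polynomial relation
\[Y^n(Y')^{n'}\big(\Theta_{n,l,c}(Y)-\Theta_{n',l',c'}(Y')\big)=0\]
is irreducible over $\CC$ for most $\nu$. It is then irreducible over $\overline K$, since a factorization over $\sC$ would give a factorization for most $\nu$. Hence $Y'$ has degree $2n'$ over $\overline K(Y)$, and
\[[K(x,y,x',y',z):K(z)]\ge[\overline K(Y,Y'):\overline K(z)]=2n\cdot2n'.\]
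By (\ref{eq 2n}), the two fields are linearly disjoint.
\end{proof}

\section{An application to the uniqueness conjecture}\label{sect uniq}
Let $(a,b,m)$ be a Markov triple with trace triple $(x,y,z)$. For $\tau=0,2,-2$, let $M$ be the odd part of $m$, $3m-2$, $3m+2$, respectively. The number $m$ divides $a^2+b^2$, which is not a multiple of $4$. By (\ref{eq lines}), the number $3m\mp2$ divides $(x\mp y)^2+4$, which is not a multiple of $16$. Thus $m/8\le M\le5m$.

Equation (\ref{eq lines}) shows that the residue class
\[r\equiv\begin{cases}x/y&\text{if }\tau=0,\\ (x\mp y)/2&\text{if }\tau=\pm2\end{cases}\pmod M\]
is a square root of $-1$. In $\ZZ[i]$ we have
\begin{equation}\label{eq r}
\zo_\tau\equiv u(r+i),\qquad\overline\zo_\tau\equiv u(r-i)\pmod M,
\end{equation}
where $u=y$ if $\tau=0$ and $u=2$ otherwise. In both cases $u$ is coprime to $M$.

A second triple $(a',b',m)$ gives a second square root $r'$. Modulo each prime power dividing $M$ we have either $r'\equiv r$ or $r'\equiv-r$. Therefore
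\[M=fg,\qquad f=\gcd(M,r-r'),\qquad g=\gcd(M,r+r'),\]
and $f,g$ are coprime. Factorizations of this kind are behind the classical uniqueness criteria. The following statement determines the size of the factors and contains Theorem \ref{thmB}.

\begin{thm}\label{thm balanced}
Let $(a,b,m)$ and $(a',b',m)$ be Markov triples with largest entry $m$ and with $\{a,b\}\ne\{a',b'\}$. Then, for each $\tau$, we have
\[f=m^{1/2+o(1)}\qquad\text{and}\qquad g=m^{1/2+o(1)}\]
as $m\to\infty$, uniformly in the two triples.
\end{thm}

\begin{proof}
It suffices to prove $\deg f=\deg g=1/2$ for every pair of sequences as in section \ref{sect two}. Since $\deg f+\deg g=1$, we only need the upper bounds.

Let $\varphi=\gcd(M,r+i,r'+i)$ in $\ZZ[i]$. Then $\ZZ[i]/\varphi\cong\ZZ/f\ZZ$, so that $|\varphi|^2=f$. Fix $h\ge1$ and $\theta>1/2$. By (\ref{eq r}), we have $\overline\zo_\tau\equiv-2iu\pmod\varphi$. Hence $\overline\zo_\tau$ is invertible modulo $\varphi^h$, and the inverse can be chosen in $\calo$. Since $\varphi$ divides $z-\tau$, the map from $\cala=K[x,y,z]$ to $R/\varphi^hR$ factors through $\cala_{\overline\zo_\tau,h}$. The same holds for the second triple.

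Apply Proposition \ref{prop half} to both sequences, with $E=K$ and $H=h$. We obtain elements $F_1,\ldots,F_\rho$ and $F'_1,\ldots,F'_{\rho'}$, and constants $C,C'$ that do not depend on $h$ and $\theta$. Let $d=\lfloor h\theta^2\rfloor+1$. By Theorem \ref{thm indep}, the $d\rho\rho'$ elements
\[z^jF_lF'_{l'}\in R\qquad(0\le j<d)\]
are linearly independent over $K$. Their images in $R/\varphi^hR$ lie in a $K[z]$-module that is generated by at most $\theta^2\rho\rho'$ elements and is annihilated by $(z-\tau)^h$. This module has dimension at most $h\theta^2\rho\rho'<d\rho\rho'$ over $K$. Hence some nonzero $K$-linear combination $G$ of our elements lies in $\varphi^hR$. Lemma \ref{lem R}(a) gives
\[h\deg\varphi\le\deg G\le h\theta^2+C+C'.\]
Letting $h\to\infty$ and $\theta\to1/2$, we obtain $\deg\varphi\le1/4$, that is, $\deg f\le1/2$.

For $g$, we use $\varphi=\gcd(M,r+i,r'-i)$, and we invert $\zo_\tau$ instead of $\overline\zo_\tau$ for the second triple. The same argument then gives $\deg g\le1/2$.
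\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $m$ is the largest entry of $n$ different triples, and let $r_1,\ldots,r_n$ be their square roots of $-1$ modulo $M$. Let $q$ run over the maximal prime powers dividing $M$. Put $\mu(q)=\log q/\log M$, and define signs $\sigma_j(q)=\pm1$ by $r_j\equiv\sigma_j(q)\,r_1\pmod q$. For $j\neq l$, Theorem \ref{thm balanced} applied to the $j$-th and the $l$-th triple gives
\[\sum_q\mu(q)\,\sigma_j(q)\sigma_l(q)=\frac{\log f-\log g}{\log M}=o(1).\]
For $j=l$ the sum equals $1$. Thus each of the prime powers $q_0$ satisfies
\[n^2\mu(q_0)\le\sum_q\mu(q)\Big(\sum_{j=1}^n\sigma_j(q_0)\sigma_j(q)\Big)^2=n+o(1).\]
Hence $q_0\le m^{1/n+o(1)}$. The powers of $2$ that divide $m$ or $3m\pm2$ are at most $8$, and the theorem follows.
\end{proof}

\begin{remark}
Fix $w\ge1$, and suppose that one of $m$, $3m-2$, $3m+2$ has at most $w$ odd prime factors. Counting square roots of $-1$ gives the classical bound $2^{w-1}$ for the multiplicity of $m$. Theorem \ref{thmC} with $n=w+1$ lowers this bound to $w$, with finitely many exceptions for each $w$.
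\end{remark}

\end{document}
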